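\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb}

\newtheorem{teo}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lema}{Lemma}[section]
\numberwithin{equation}{section}

\def\ep{\varepsilon}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\E{\mathbb E}
\def\PP{\mathbb P}
\def\U{\mathcal U}
\def\X{\mathcal X}
\def\I{\mathcal I}
\def\m{\mathfrak m}
\DeclareMathOperator{\Cov}{Cov}

\begin{document}

\title[Absorption with random initial data]{Asymptotic behavior for the Allen--Cahn equation and the heat equation with absorption from random data. The critical case without weak coupling}
\author{Claude}
\date{Autonomous unpublished manuscript}

\thanks{2020 {\it Mathematics Subject Classification} 35K57, 35B40, 35R60, 60F05.}
\keywords{Absorption, Allen--Cahn equation, random initial data, critical exponent, association.}

\begin{abstract}
We find the large time behavior of the solution to $u_t=\Delta u-|u|^{p-1}u$ in $\R^N$, $p\ge1+4/N$, when the datum is a stationary, symmetric, associated random field with rapidly decaying correlations. The datum need not be small or Gaussian. In the critical case $p=1+4/N$, the field $(t\log t)^{N/4}u(\sqrt t\,x,t)$ converges in law to a Gaussian field that is the same for all such data. As a consequence, we treat the planar Allen--Cahn equation started from white noise mollified at scale $\ep$, without the attenuation of the noise required in earlier work. The solution is of order $|\log\ep|^{-1/2}$, its Gaussian limit does not depend on the strength of the noise, and the phases later separate along the nodal set of a Bargmann--Fock field.
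\end{abstract}

\maketitle

\section{Introduction}

This paper is about the large time behavior of the solution to
\begin{equation}\label{problem}
\begin{aligned}
&u_t=\Delta u-|u|^{p-1}u\qquad\mbox{in }\R^N\times(0,\infty),\\
&u(x,0)=u_0(x),
\end{aligned}
\end{equation}
when $u_0$ is a measurable random field. We regard $u_0$ as a random element of $\X=L^1(\R^N,e^{-|x|}dx)$ and make three assumptions.
\begin{enumerate}
\item[(H1)] The law of $u_0$ is invariant under translations by $\Z^N$ and under $u_0\mapsto-u_0$.
\item[(H2)] $\Cov(F(u_0),H(u_0))\ge0$ for all bounded, continuous, nondecreasing functions $F,H:\X\to\R$.
\item[(H3)] $u_0$ is not almost surely zero, and $|\E[u_0(x)u_0(y)]|\le C_k(1+|x-y|)^{-k}$ for every $k$.
\end{enumerate}
Property (H2), called association, is preserved under limits in $\X$. The assumptions hold if $u_0$ is constant on the unit cubes and its values are independent copies of a symmetric variable with finite, positive variance \cite{EPW}. They also hold if these values are the spins of the nearest neighbor Ising ferromagnet at zero field above the critical temperature \cite{ABF,FKG}. A third example is any nonzero, centered, stationary Gaussian field with continuous, nonnegative, rapidly decaying covariance \cite{P}.

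Such a datum is not integrable and does not decay. The heat flow reduces it to size $t^{-N/4}$ through cancellations alone. Diffusion and absorption are therefore in balance when $p=1+4/N$.

For $N=2$ the critical power is the cubic one, and this case governs the Allen--Cahn equation
\begin{equation}\label{AC}
\begin{aligned}
&u^\ep_t=\Delta u^\ep+\m u^\ep-(u^\ep)^3\qquad\mbox{in }\R^2\times(0,\infty),\\
&u^\ep(x,0)=\lambda\,(\varphi_\ep*\xi)(x).
\end{aligned}
\end{equation}
Here $\xi$ is white noise, $\m\in\R$, $\lambda>0$, and $\varphi_\ep=\ep^{-2}\varphi(\cdot/\ep)$ with $\varphi\ge0$ a Schwartz function of integral one. For $\m>0$ this is a standard model of a system quenched from a disordered state. In the physics literature the phases that emerge are described by the sign of a smooth Gaussian field \cite{B,OJK}.

\medskip

For deterministic nonnegative data, problem \eqref{problem} is well understood. Gmira and V\'eron \cite{GV} considered integrable data and found a logarithmic correction at $p=1+2/N$ (see also \cite{BKL}). Kamin and Peletier \cite{KP} considered data that behave like $|x|^{-\alpha}$, $\alpha<N$, for which the threshold is $p=1+2/\alpha$. Terra and Wolanski \cite{TW} obtained the supercritical result for such data when the diffusion is nonlocal.

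For \eqref{AC}, the results known to us require $\lambda$ to vanish with $\ep$. Hairer, L\^e and Rosati \cite{HLR} take $\lambda$ to be a positive power of $\ep$. They prove that interfaces form along the nodal set of a Bargmann--Fock field and then move by mean curvature. Gabriel, Rosati and Zygouras \cite{GRZ} reach the weak coupling regime $\lambda=\hat\lambda|\log\ep|^{-1/2}$ with $\hat\lambda$ small. In our normalization they obtain
\begin{equation}\label{weak}
|\log\ep|^{1/2}u^\ep(\cdot,t)\to\Big(\frac1{\hat\lambda^2}+\frac3{2\pi}\Big)^{-1/2}e^{\m t}e^{t\Delta}\xi .
\end{equation}
Castillo and Dunlap \cite{CD} extend this to every finite $\hat\lambda$ and to other nonlinearities. For the cubic equation with Gaussian data in dimension $N\ge3$, which is supercritical, a central limit theorem is given in \cite{PY}.

These works leave open the planar problem with $\lambda$ fixed, that is, with white noise itself as the limiting datum. In weak coupling the nonlinearity is small on each dyadic range of times. When $\lambda$ is fixed it is of order one at times of order $\ep^2$, so the Gaussian structure of the datum is lost at once. To the best of our knowledge, the size and the limit law of $u^\ep$ have not been determined in this case.

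\medskip

Our aim is to solve this problem, together with its analogue in every dimension and for all data satisfying (H1)--(H3). Let $\Psi$ be the Bargmann--Fock field, normalized as the centered Gaussian field with covariance $e^{-|x-y|^2/8}$. We prove in Theorem \ref{main} that, if $p=1+4/N$,
\begin{equation}\label{intro-main}
(t\log t)^{N/4}\,u(\sqrt t\,x,t)\to\big(p(p-1)\,\E|\Psi(0)|^{4/N}\big)^{-N/4}\,\Psi(x)\quad\mbox{as }t\to\infty,
\end{equation}
in law and with all moments. The limit does not depend on the law of $u_0$. For instance, for the cubic equation in the plane,
$$
\E\,u(x,t)^2\sim\frac1{6\,t\log t}.
$$
If $p>1+4/N$, then $t^{N/4}u(\sqrt t\,x,t)$ converges to a nonzero multiple of $\Psi$.

For \eqref{AC} we deduce in Theorem \ref{teo-AC} that, for every fixed $\lambda>0$, \eqref{weak} holds in law with $\hat\lambda=\infty$. For $\m=1$ we also show that the phases separate at a time close to $\frac12\log|\log\ep|$, according to the sign of $\Psi$.

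\medskip

The scheme of the proof comes from \cite{TW}. There, the solution is compared with the solution of the linear equation that agrees with it at a late time $s$. One shows that $u(\cdot,s)$ keeps the spatial behavior of $u_0$, so that the linear theory applies to it. Then one bounds the Duhamel remainder by splitting the time integral at $t/2$ and using an $L^q$ estimate of the kernel on the first part. In our setting, the behavior that is kept is association together with the decay of correlations.

With $s$ fixed, this scheme covers only supercritical exponents, as is pointed out in \cite{TW}. To reach the critical one we let $s$ depend on $t$. The choice is made in terms of the integral $M(t)$ of the covariance of $u(\cdot,t)$, which plays the role of the mass in \cite{GV}. Association makes $M$ nonincreasing, and we show that it tends to zero however large the datum is. We then restart at $s=tM(t)^8$. This time is early enough for the heat flow to make the field Gaussian, and late enough for the remainder to be negligible. The outcome is a differential equation for $M$, which yields \eqref{intro-main}.

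Association as a tool for central limit theorems goes back to Newman \cite{N}. The comparison principle was used in \cite{CD} to bound the dependence of the solution on the noise by the heat kernel, and we rely on the same bound.

Hypothesis (H2) is used throughout, so we say nothing about data with negative correlations. We also leave aside the range $p<1+4/N$, where the bound \eqref{universal} below forces a faster decay, and the motion of the interfaces of \eqref{AC} after they have formed.

\medskip

Section \ref{prelim} contains inequalities for associated variables and the analysis of the heat equation with random data. In Section \ref{existence} we construct the solution to \eqref{problem} and show that it inherits the properties of the datum. The main theorem is stated and proved in Section \ref{result}, and it is applied to \eqref{AC} in Section \ref{allen}.

\section{Associated fields and the homogeneous equation}\label{prelim}

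Here we describe the heat flow of an associated field, with estimates that are uniform in its correlation length.

We write $G_t(x)=(4\pi t)^{-N/2}e^{-|x|^2/4t}$, $Q=[0,1)^N$ and $f(a)=|a|^{p-1}a$. The truncation of $a$ at level $\delta$ is $[a]_\delta=\max\{-\delta,\min\{a,\delta\}\}$. The norm $\|\cdot\|_q$ is always that of $L^q$ of the probability space. If $H(x,y)\ge0$ satisfies $H(x+j,y+j)=H(x,y)$ for $j\in\Z^N$, we set
$$
\I(H)=\int_Q\int_{\R^N}H(x,y)\,dy\,dx .
$$
This quantity is unchanged if we exchange the two variables of $H$, or translate either of them.

A random vector $X$ is \emph{associated} if $\Cov(F(X),H(X))\ge0$ for all bounded, continuous, nondecreasing $F$ and $H$. By truncation, it is enough that $F(X)$ and $H(X)$ be square integrable instead of bounded. A field is associated if its values at any finite set of points are. The following facts are elementary, and the first one goes back to \cite{N}.

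\begin{lema}\label{assoc}
\begin{enumerate}
\item Let $X=(X_1,\dots,X_n)$ be associated and square integrable. Let $F$ and $H$ be Lipschitz in the $i$-th variable with constants $a_i$ and $b_i$. Then
$$
|\Cov(F(X),H(X))|\le\sum_{i,j}a_ib_j\Cov(X_i,X_j).
$$
\item Let $(Y,Z)$ be associated, bounded and centered. Then $\|Y\|_q\le\|Y+Z\|_q$ for every even integer $q$.
\item Let $(Y,Z)$ be associated, with $\|Y\|_q,\|Z\|_q\le c_q$ for all $q<\infty$. Let $h$ be either $f$ or the identity. Then
$$
0\le\Cov(f(Y),h(Z))\le C\Cov(Y,Z)^{1/2},
$$
where $C$ depends only on $p$ and the constants $c_q$.
\end{enumerate}
\end{lema}

\begin{proof}
(1) Let $A=\sum a_iX_i$ and $B=\sum b_jX_j$. The variables $A\pm F$ and $B\pm H$ are nondecreasing functions of $X$. Adding $\Cov(A+F,B\pm H)\ge0$ and $\Cov(A-F,B\mp H)\ge0$, we get $\Cov(A,B)\pm\Cov(F,H)\ge0$.

(2) By convexity $(Y+Z)^q\ge Y^q+qY^{q-1}Z$, and $\E[Y^{q-1}Z]=\Cov(Y^{q-1},Z)\ge0$.

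(3) Let $c=\Cov(Y,Z)$. We may assume $c<1$. For $A\ge1$, replacing $Y,Z$ by $[Y]_A,[Z]_A$ changes $\Cov(f(Y),h(Z))$ by at most $CA^{-2(p-1)}$, because of the moment bounds. After this replacement the covariance is at most $p^2A^{2(p-1)}c$, by (1). Take $A^{2(p-1)}=c^{-1/2}$, or let $A\to\infty$ if $c=0$.
\end{proof}

When $X$ is bounded, the Lipschitz constants in (1) need only hold on a box containing its range.

We turn to the heat equation. We denote by $\kappa(X_1,\dots,X_q)$ the joint cumulant of $X_1,\dots,X_q$. The splitting of points into two distant groups in the next proof is a standard device for weakly dependent variables (see, for instance, \cite{DL}).

\begin{prop}\label{linear}
Let $s\ge1$ and let $w$ be a continuous associated field that satisfies (H1). Assume that $R_w(x,y)=\E[w(x)w(y)]$ and $w$ obey
\begin{equation}\label{hyp-w}
|w|\le B_0s^{-N/4},\qquad R_w(x,y)\le B_ks^{-N/2}\Big(1+\frac{|x-y|}{\sqrt s}\Big)^{-k}\quad\mbox{for all }k\ge1.
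\end{equation}
Let $M_w=\I(R_w)$ and $v(\cdot,t)=G_{t-s}*w$. Then, for $t\ge2s$, $t_i\ge t$ and $x,x_i\in\R^N$,
\begin{enumerate}
\item $\big|\E[v(x_1,t_1)v(x_2,t_2)]-M_wG_{t_1+t_2}(x_1-x_2)\big|\le C(s/t)^{1/2}\,t^{-N/2}$.
\smallskip
\item $\big|\kappa\big(v(x_1,t_1),\dots,v(x_q,t_q)\big)\big|\le C_q(s/t)^{N(q-2)/4}\,t^{-Nq/4}$ for $q\ge3$.
\smallskip
\item $t^{N/4}\|v(x,t)\|_q\le C_q\big(M_w^{1/2}+(s/t)^{1/8}\big)$ for $1\le q<\infty$.
\end{enumerate}
The constants depend only on $N$, $q$ and the $B_k$.
\end{prop}

\begin{proof}
(1) The expectation equals
$$
\iint G_{t_1-s}(x_1-y)\,G_{t_2-s}(x_2-y')\,R_w(y,y')\,dy'\,dy .
$$
By \eqref{hyp-w}, $\int|y-y'|R_w(y,y')\,dy'\le C\sqrt s$. Also, $|\nabla G_{t_2-s}|\le Ct^{-(N+1)/2}$. Hence, with an error at most $C\sqrt s\,t^{-(N+1)/2}$, we may replace $y'$ by $y$ in the second factor. We are left with $\int\psi(y)b(y)\,dy$, where
$$
\psi(y)=G_{t_1-s}(x_1-y)\,G_{t_2-s}(x_2-y),\qquad b(y)=\int R_w(y,y')\,dy'.
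$$
The function $b$ is periodic and bounded, and its mean is $M_w$. Poincar\'e's inequality in each unit cube gives
$$
\Big|\int\psi\,(b-M_w)\Big|\le C\|\nabla\psi\|_{L^1(\R^N)}\le Ct^{-(N+1)/2}.
$$
Finally, $\int\psi=G_{t_1+t_2-2s}(x_1-x_2)$, which differs from $G_{t_1+t_2}(x_1-x_2)$ by at most $Cs\,t^{-N/2-1}$.

(2) Let $y_1,\dots,y_q$ be points with diameter $D$. Their indices can be divided into two nonempty sets $I$ and $I^c$ such that $|y_i-y_j|\ge D/q$ for $i\in I$, $j\in I^c$. Let $\tilde w$ be an independent copy of $w$. Put $Y_i=w(y_i)$ for $i\in I$ and $Y_i=\tilde w(y_i)$ for $i\in I^c$, so that $\kappa(Y_1,\dots,Y_q)=0$. For any set of indices $J$, Lemma \ref{assoc}(1) gives
$$
\begin{aligned}
\Big|\E\prod_{i\in J}w(y_i)-\E\prod_{i\in J}Y_i\Big|&=\Big|\Cov\Big(\prod_{i\in J\cap I}w(y_i),\prod_{i\in J\setminus I}w(y_i)\Big)\Big|\\
&\le C_{q,k}\,s^{-N|J|/4}\Big(1+\frac D{\sqrt s}\Big)^{-k}.
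\end{aligned}
$$
A cumulant is a linear combination, over the partitions of the indices, of products of such moments. Therefore,
$$
|\kappa(w(y_1),\dots,w(y_q))|\le C_{q,k}\,s^{-Nq/4}\Big(1+\frac D{\sqrt s}\Big)^{-k}.
$$
For $k$ large, the integral of the right hand side over any $q-1$ of the variables is at most $C_qs^{N(q-2)/4}$. By multilinearity and H\"older's inequality, the cumulant in (2) is then at most
$$
C_qs^{N(q-2)/4}\prod_{i=1}^q\|G_{t_i-s}\|_{L^q(\R^N)}\le C_qs^{N(q-2)/4}\,t^{-N(q-1)/2},
$$
as claimed.

(3) We may take $q$ even. The odd cumulants of $t^{N/4}v(x,t)$ vanish by symmetry. The cumulant of even order $j$ is bounded by $C_j(M_w^{1/2}+(s/t)^{1/8})^j$. This follows from (1) if $j=2$, and from (2) if $j\ge4$, since then $N(j-2)/4\ge j/8$. It remains to write the moment of order $q$ as a sum of products of cumulants.
\end{proof}

\section{Construction and first properties of the solution}\label{existence}

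In this section $p>1$ is arbitrary. We set $\beta=1/(p-1)$ and $\gamma=2p\beta$.

For bounded data, \eqref{problem} has a unique bounded solution, which is classical for $t>0$. Comparison with the solution of $y'=-y^p$ that is infinite at $t=0$ gives
\begin{equation}\label{universal}
|u(x,t)|\le(\beta/t)^\beta .
\end{equation}
Since $f$ is nondecreasing, any two solutions satisfy
\begin{equation}\label{contraction}
(\tilde u-u)_+(\cdot,t)\le G_{t-s}*(\tilde u-u)_+(\cdot,s),\qquad 0\le s<t.
\end{equation}
For $u_0\in\X$ we define $u$ as the limit of the solutions with data $[u_0]_n$, which exists by \eqref{contraction}. It is a classical solution for $t>0$, it satisfies \eqref{universal} and \eqref{contraction}, and $u(\cdot,t)\to u_0$ in $\X$ as $t\to0$. Moreover, $u(x,t)$ is an odd, continuous, nondecreasing function of $u_0\in\X$.

From now on $u_0$ satisfies (H1)--(H3). Then $u(x,t)$ is centered, and we define
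$$
R(x,y,t)=\E[u(x,t)u(y,t)],\qquad K(x,y,t)=\E[f(u(x,t))\,u(y,t)],
$$
$$
M(t)=\I(R(\cdot,\cdot,t)).
$$
The solution of the heat equation that agrees with $u$ at time $s\ge0$ is denoted by
$$
v^s(\cdot,t)=G_{t-s}*u(\cdot,s),\qquad t>s.
$$

\begin{teo}\label{first}
For each $t>0$ the field $u(\cdot,t)$ is associated and satisfies (H1). In addition,
\begin{enumerate}
\item If $0\le s<t$, then $0\le R(x,y,t)\le\E[v^s(x,t)v^s(y,t)]$. If $s>0$ and $q$ is even, then $\|u(x,t)\|_q\le\|v^s(x,t)\|_q$.
\smallskip
\item For $t\ge1$ and every $k$,
$$
R(x,y,t)\le B_k\,t^{-N/2}\Big(1+\frac{|x-y|}{\sqrt t}\Big)^{-k}.
$$
\item $M$ is positive, bounded and $C^1$ on $(0,\infty)$, with $M'=-2\,\I(K)$ and $0\le K\le(p\beta/t)R$. In particular,
\begin{equation}\label{ratio}
1\le M(s)/M(t)\le(t/s)^\gamma\qquad\mbox{for }0<s\le t.
\end{equation}
\item For $t\ge1$, $\delta>0$, $\rho\ge1$ and every $k$,
$$
-M'(t)\le2p\,\delta^{p-1}M(t)+C\rho^N t^{\frac N2-(p+1)\beta}\sup_x\PP\big(|u(x,t)|>\delta\big)+\frac{C_k}{t\rho^k}.
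$$
\end{enumerate}
\end{teo}

\begin{proof}
The first assertion holds because the solution map is continuous, nondecreasing and odd, and commutes with translations.

(1) Let $Z(x)=v^s(x,t)-u(x,t)$. If $u_0\le\tilde u_0$, then \eqref{contraction} gives $0\le\tilde u-u\le\tilde v^s-v^s$ at time $t$. So $Z(x)$ is also a nondecreasing function of $u_0$. It is continuous and odd as well. Thus the variables $u(x,t)$, $u(y,t)$, $Z(x)$, $Z(y)$ are centered and associated. When we expand $\E[v^s(x,t)v^s(y,t)]$ we obtain $R(x,y,t)$ and three nonnegative covariances. The bound on the moments is Lemma \ref{assoc}(2).

(2) By (1) with $s=0$ and (H3), for all $t>0$,
\begin{equation}\label{R-conv}
R(x,y,t)\le C_k\big(G_{2t}*(1+|\cdot|)^{-N-k}\big)(x-y).
\end{equation}
For $k\ge1$ the right hand side is at most $Ct^{-N/2}$. It is also at most $CG_{2t}((x-y)/2)+C|x-y|^{-N-k}$. For $t\ge1$ these two bounds give (2).

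(3) By \eqref{R-conv}, $M$ is bounded. On the range allowed by \eqref{universal} we have $0\le f'\le p\beta/t$. Hence $0\le K\le(p\beta/t)R$, by association and Lemma \ref{assoc}(1).

For $t\ge s>0$, the product $u(x,t)u(y,t)$ is a bounded solution of the heat equation in $\R^{2N}$ with source $-f(u(x,t))u(y,t)-u(x,t)f(u(y,t))$. We write Duhamel's formula, take expectations and apply $\I$. By the invariances of $\I$ we get
$$
M(t)=M(s)-2\int_s^t\I(K(\cdot,\cdot,r))\,dr .
$$
The integrand is continuous, by dominated convergence. Thus $-\gamma M/t\le M'\le0$.

For all small $t$, the function $u(\cdot,t)$ is nonzero with positive probability. Since $R$ is continuous and nonnegative, $M(t)>0$ for these $t$. The differential inequality now gives $M>0$ for all times, and \eqref{ratio}.

(4) Write $f(a)=f([a]_\delta)+g(a)$. The first term has Lipschitz constant $p\delta^{p-1}$, so it contributes at most $p\delta^{p-1}R$ to $K$. The function $g$ vanishes on $[-\delta,\delta]$, and $|g|\le|f|$, $0\le g'\le f'$. By \eqref{universal} and Lemma \ref{assoc}(1),
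$$
\E[g(u(x,t))u(y,t)]\le\min\Big\{Ct^{-(p+1)\beta}\,\PP\big(|u(x,t)|>\delta\big),\ \frac{p\beta}t\,R(x,y,t)\Big\}.
$$
We integrate the first bound over $|x-y|\le\rho\sqrt t$ and the second one, using (2), over the complement.
\end{proof}

\section{Large time behavior for the equation with absorption}\label{result}

We now assume $p\ge1+4/N$. Let $\U(\cdot,t)=G_t*\xi$ be the solution of the heat equation in $\R^N$ with white noise datum. It is the centered Gaussian field with
$$
\E[\U(x,t)\,\U(x',t')]=G_{t+t'}(x-x').
$$
In particular, $\U(\cdot,1)$ has the law of $(8\pi)^{-N/4}\Psi$. Our main result, which contains \eqref{intro-main}, is the following.

\begin{teo}\label{main}
Let $u_0$ satisfy (H1)--(H3), let $p\ge1+4/N$ and let $u$ be the solution to \eqref{problem}. Then
\begin{equation}\label{clt}
T^{N/4}M(T)^{-1/2}\,u(\sqrt T\,x,Tt)\to\U(x,t)\quad\mbox{as }T\to\infty,
\end{equation}
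in law for the locally uniform topology on $\R^N\times(0,\infty)$. The joint moments of the values at finitely many points converge too.

If $p>1+4/N$, then $M(t)$ tends to a positive limit. If $p=1+4/N$, then
\begin{equation}\label{mass}
\lim_{t\to\infty}(\log t)^{N/2}M(t)=\Big(\frac{8\pi}{p(p-1)\,\E|\Psi(0)|^{4/N}}\Big)^{N/2}.
\end{equation}
\end{teo}

We prepare the proof with two propositions. The first one says that $M$ controls all the moments and the correlations of the solution. It is stated for the normalized field
$$
W(x,t)=t^{N/4}M(t)^{-1/2}u(x,t).
$$

\begin{prop}\label{apriori}
For $t\ge1$, $q<\infty$ and every $k$,
\begin{equation}\label{W}
\|W(x,t)\|_q\le C_q,\qquad0\le\E[W(x,t)W(y,t)]\le C_k\Big(1+\frac{|x-y|}{\sqrt t}\Big)^{-k}.
\end{equation}
If $p>1+4/N$, then $M(t)\to M_\infty>0$. If $p=1+4/N$, then $M(t)\to0$, and the time $s(t)=tM(t)^8$ satisfies
\begin{equation}\label{slow}
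s(t)\to\infty,\qquad M(s(t))/M(t)\to1 .
\end{equation}
\end{prop}

\begin{proof}
For $t$ in a bounded subset of $[1,\infty)$, \eqref{W} follows from \eqref{universal} and Theorem \ref{first}. So we only consider large $t$.

Assume first that $p>1+4/N$. Proposition \ref{linear} with $s=1$ and $w=u(\cdot,1)$, combined with Theorem \ref{first}(1), gives $\|u(x,t)\|_q\le C_qt^{-N/4}$. Choose $\eta>0$ such that $\sigma=(p-1)(N/4-\eta)>1$. Apply Theorem \ref{first}(4) with $\delta=t^{\eta-N/4}$ and $\rho=t$. By Markov's inequality, $\PP(|u(x,t)|>\delta)\le C_qt^{-\eta q}$. With $q$ and $k$ large we obtain
$$
-M'\le Ct^{-\sigma}M+Ct^{-\gamma-2}\le C(t^{-\sigma}+t^{-2})M,
$$
where we have used that $M(t)\ge M(1)t^{-\gamma}$. Hence $M_\infty>0$, and \eqref{W} follows from the moment bound and Theorem \ref{first}(2).

\medskip

Let now $p=1+4/N$, so that $\beta=N/4$. The field $U=t^{N/4}u$ satisfies $|U|\le B_0:=\beta^\beta$. By Theorem \ref{first}, $w=u(\cdot,s)$ satisfies \eqref{hyp-w} with constants that do not depend on $s\ge1$, and $M_w=M(s)$. Consequently,
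\begin{equation}\label{restart}
\|U(x,t)\|_q\le C_q\big(M(s)^{1/2}+(s/t)^{1/8}\big)\qquad\mbox{for }1\le s\le t/2 .
\end{equation}
Moreover, since $N(p+1)/4=N/2+1$,
\begin{equation}\label{dM}
-tM'(t)=2\,t^{-N/2}\int_Q\int_{\R^N}\E[f(U(x,t))\,U(y,t)]\,dy\,dx .
\end{equation}

\smallskip
\noindent\emph{Step 1: $M$ tends to zero.} Suppose that $M(t)\ge c>0$ for all $t$. By Theorem \ref{first}(2) there is a $\rho$ such that
$$
t^{-N/2}\int_Q\int_{|y-x|\le\rho\sqrt t}\E[U(x,t)U(y,t)]\,dy\,dx\ge\frac c2\qquad\mbox{for }t\ge1 .
$$
The function $a\mapsto f(a)-p\delta^{p-1}(a-[a]_\delta)$ is nondecreasing. So, by association,
$$
\E[f(U(x,t))U(y,t)]\ge p\delta^{p-1}\big(\E[U(x,t)U(y,t)]-\delta B_0\big).
$$
The integrand in \eqref{dM} is nonnegative, and we may keep only the region $|y-x|\le\rho\sqrt t$. This gives $-tM'\ge p\delta^{p-1}(c-C\delta\rho^N)$, which is a positive constant if $\delta$ is small. Then $M$ would become negative, a contradiction.

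\smallskip
\noindent\emph{Step 2: $M$ varies slowly.} Take $s=tM(t)^{1/(2\gamma)}$ in \eqref{restart}. This is allowed for large $t$: we have $s\le t/2$ by Step 1, and $s\ge c\sqrt t$ by \eqref{ratio}. Again by \eqref{ratio}, $M(s)\le M(t)^{1/2}$. As $\gamma>2$, we find that
$$
\|U(x,t)\|_q\le C_qM(t)^{2\nu},\qquad\nu=\frac1{32\gamma}.
$$
The exponent $\nu$ does not depend on $q$. Therefore,
$$
\PP\big(|U(x,t)|>M(t)^\nu\big)\le C_qM(t)^{\nu q}\qquad\mbox{for every }q.
$$
Apply Theorem \ref{first}(4) with $\delta=t^{-N/4}M(t)^\nu$ and $\rho=1/M(t)$. Setting $\mu=\nu(p-1)$ and taking $q$ and $k$ large, we get
$$
-tM'\le2pM^{1+\mu}+C_qM^{\nu q-N}+C_kM^k\le CM^{1+\mu}.
$$
After enlarging $C$, the bound $-tM'\le CM^{1+\mu}$ holds for all $t\ge1$. Integrating it,
\begin{equation}\label{log}
M(t)^{-\mu}-M(s)^{-\mu}\le C\log(t/s)\qquad\mbox{for }1\le s\le t .
\end{equation}
With $s=1$ this shows that $M(t)\ge c(1+\log t)^{-1/\mu}$, whence $s(t)\to\infty$. With $s=s(t)$ it shows that
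$$
0\le1-\Big(\frac{M(t)}{M(s(t))}\Big)^\mu\le CM(t)^\mu\log\frac1{M(t)}\to0 .
$$
This proves \eqref{slow}.

\smallskip
\noindent\emph{Step 3: proof of \eqref{W}.} Let $s=s(t)$, so that $(s/t)^{1/8}=M(t)$. The bound on the moments follows from \eqref{restart} and \eqref{slow}. Next, let $z=(x-y)/\sqrt t$. By Theorem \ref{first}(1) and Proposition \ref{linear}(1),
$$
\E[U(x,t)U(y,t)]\le M(s)G_2(z)+CM(t)^4 .
$$
By Theorem \ref{first}(2), the left hand side is also at most $B_{2k}(1+|z|)^{-2k}$. Hence,
$$
\E[U(x,t)U(y,t)]\le M(s)G_2(z)+C\min\{M(t)^4,(1+|z|)^{-2k}\}\le\frac{C_kM(t)}{(1+|z|)^k}.\qedhere
$$
\end{proof}

From \eqref{W} and Lemma \ref{assoc}(3) we deduce that, for $h=f$ or $h$ the identity, and for every $k$,
\begin{equation}\label{fW}
0\le\E[f(W(x,t))\,h(W(y,t))]\le C_k\Big(1+\frac{|x-y|}{\sqrt t}\Big)^{-k},\qquad t\ge1 .
\end{equation}
We use this to estimate the Duhamel remainder.

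\begin{prop}\label{duhamel}
\begin{enumerate}
\item For $1\le s\le t/2$,
$$
t^{N/4}\|u(x,t)-v^s(x,t)\|_2\le C\int_s^tr^{-N(p-1)/4}M(r)^{p/2}\,dr .
$$
\item For $2\le t\le t'\le2t$ and $q<\infty$,
$$
\|u(x,t)-u(x',t')\|_q\le C_q\,t^{-N/4}M(t)^{1/2}\,\frac{|x-x'|+|t-t'|^{1/2}}{\sqrt t}.
$$
\end{enumerate}
\end{prop}

\begin{proof}
(1) Let $F(y,r)=f(u(y,r))=r^{-Np/4}M(r)^{p/2}f(W(y,r))$. Then
$$
u(\cdot,t)-v^s(\cdot,t)=-\int_s^tG_{t-r}*F(\cdot,r)\,dr .
$$
For $r\ge t/2$ we use \eqref{W} and the fact that $G_{t-r}$ has integral one:
$$
\|G_{t-r}*F(x,r)\|_2\le Cr^{-Np/4}M(r)^{p/2}\le Ct^{-N/4}r^{-N(p-1)/4}M(r)^{p/2}.
$$
For $r\le t/2$ we use \eqref{fW} and the $L^2$ norm of the kernel:
$$
\begin{aligned}
\|G_{t-r}*F(x,r)\|_2^2&\le\|G_{t-r}\|_{L^2(\R^N)}^2\,\sup_y\int\E[F(y,r)F(y',r)]\,dy'\\
&\le Ct^{-N/2}r^{-N(p-1)/2}M(r)^p .
\end{aligned}
$$
Integrating in $r$ we obtain (1).

(2) Let $a=t^{-N/4}M(t)^{1/2}$. By \eqref{W}, \eqref{ratio} and \eqref{universal}, we have $\|u(y,r)\|_q\le C_qa$ and $\|F(y,r)\|_q\le C_qa/t$ for $r\in[t/2,2t]$. We differentiate Duhamel's formula started at $t/2$. Since $\|\nabla G_r\|_{L^1(\R^N)}=Cr^{-1/2}$, we get $\|\nabla u(y,t)\|_q\le C_qa/\sqrt t$. Duhamel's formula started at $t$ then gives
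$$
\|u(x',t')-u(x',t)\|_q\le C_qa\Big(\frac{(t'-t)^{1/2}}{\sqrt t}+\frac{t'-t}t\Big),
$$
and (2) follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By \eqref{W}, \eqref{ratio}, Proposition \ref{duhamel}(2) and Kolmogorov's criterion, the fields in \eqref{clt} are tight, and their values are bounded in every $L^q$. So, to prove \eqref{clt} with its moments, it suffices to identify the limit at finitely many points $(x_i,t_i)$. For $s\ge1$ let
$$
V_i=T^{N/4}M(T)^{-1/2}\,v^s(\sqrt T\,x_i,Tt_i).
$$

Suppose that $p>1+4/N$ and fix $s$. Proposition \ref{linear} applies to $w=u(\cdot,s)$, with constants depending on $s$. As $T\to\infty$, the cumulants of $(V_i)$ converge to those of the Gaussian vector $(M(s)/M_\infty)^{1/2}\,\U(x_i,t_i)$. Hence $(V_i)$ converges in law to this vector. By Proposition \ref{duhamel}(1), $V_i$ differs from the left hand side of \eqref{clt} at $(x_i,t_i)$ by at most $Cs^{1-N(p-1)/4}$ in $L^2$, with $C$ independent of $s$ and $T$. Letting $s\to\infty$ we obtain \eqref{clt}.

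Suppose that $p=1+4/N$ and take $s=s(T)$, so that $s/T=M(T)^8$. Now the constants in Proposition \ref{linear} do not depend on $s$. By part (1) of that proposition and \eqref{slow},
$$
\E[V_iV_j]=\frac{M(s)}{M(T)}\,G_{t_i+t_j}(x_i-x_j)+O\big(M(T)^3\big)\to G_{t_i+t_j}(x_i-x_j).
$$
By part (2), the joint cumulants of order $q\ge3$ are at most $C_qM(T)^{2N(q-2)-q/2}$, which tends to zero. Thus $(V_i)$ converges in law to $(\U(x_i,t_i))$. By Proposition \ref{duhamel}(1), the $L^2$ distance from $V_i$ to the left hand side of \eqref{clt} is at most
$$
C\,\frac{M(s)^{p/2}}{M(T)^{1/2}}\,\log\frac{Tt_i}s\le CM(T)^{(p-1)/2}\log\frac1{M(T)}\to0 .
$$
So \eqref{clt} holds in this case too.

\medskip

It remains to prove \eqref{mass}. In terms of $W$, identity \eqref{dM} reads
$$
\frac{-tM'(t)}{M(t)^{(p+1)/2}}=2\int_Q\int_{\R^N}\E\big[f(W(x,t))\,W(x+\sqrt t\,z,t)\big]\,dz\,dx .
$$
Fix $x$ and $z$. By \eqref{clt} and the uniform integrability provided by \eqref{W}, the integrand converges to
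$$
\E[f(\U(0,1))\,\U(z,1)]=G_2(z)\,\E f'(\U(0,1))=G_2(z)\,\frac p{8\pi}\,\E|\Psi(0)|^{4/N}.
$$
The first equality is Gaussian integration by parts. By \eqref{fW} we may pass to the limit under the integral. Since $\int G_2=1$ and $(p-1)/2=2/N$, we conclude that
$$
t\,\frac d{dt}\big(M(t)^{-2/N}\big)\to\frac{p(p-1)}{8\pi}\,\E|\Psi(0)|^{4/N}.
$$
Integration gives \eqref{mass}.
\end{proof}

\section{The Allen--Cahn equation with white noise datum}\label{allen}

In this last section $N=2$ and $p=3$, so \eqref{mass} becomes $M(t)\sim4\pi/(3\log t)$. The solution to \eqref{AC} is constructed by truncating the datum, as in Section \ref{existence}. We write $\ell=|\log\ep|$.

\begin{teo}\label{teo-AC}
Fix $\lambda>0$ and let $u^\ep$ be the solution to \eqref{AC}. The following limits hold as $\ep\to0$, in the sense of finite dimensional distributions.
\begin{enumerate}
\item For every $\m\in\R$,
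$$
\ell^{1/2}\,u^\ep(x,t)\to\sqrt{2\pi/3}\;e^{\m t}\,\U(x,t),\qquad x\in\R^2,\ t>0 .
$$
\item Let $\m=1$ and let $\tau=\frac12\log\ell+\frac12\log\log\ell+O(1)$ be the larger root of $e^{2\tau}=12\,\tau\ell$. Then
$$
u^\ep(\sqrt\tau\,x,\tau+t)\to\frac{\Psi(x)}{\sqrt{e^{-2t}+\Psi(x)^2}},\qquad x\in\R^2,\ t\in\R .
$$
\end{enumerate}
\end{teo}

\begin{proof}
Let $\bar u$ be the solution to \eqref{AC} with the same datum and $\m=0$. By the scaling of white noise, $\bar u$ has the law of $\ep^{-1}u(x/\ep,t/\ep^2)$, where $u$ solves \eqref{problem} with $u_0=\lambda\varphi*\xi$. This datum is Gaussian with nonnegative, rapidly decaying covariance, so it satisfies (H1)--(H3). From \eqref{W}, \eqref{mass} and \eqref{universal},
$$
\|\bar u(x,t)\|_6\le C\big(t\log(2+t/\ep^2)\big)^{-1/2}\qquad\mbox{for all }t>0 .
$$
The function $z=e^{-\m t}u^\ep-\bar u$ vanishes initially and satisfies
$$
z_t-\Delta z+e^{2\m t}\big((\bar u+z)^3-\bar u^3\big)=(1-e^{2\m t})\,\bar u^3 .
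$$
The last term on the left has the sign of $z$. The maximum principle, applied first with truncated data, gives
$$
|z(\cdot,t)|\le\int_0^t|e^{2\m r}-1|\;G_{t-r}*|\bar u(\cdot,r)|^3\,dr .
$$
We take $L^2$ norms and treat $r<\ep$ and $r\ge\ep$ separately. The result is
\begin{equation}\label{z}
\|z(x,t)\|_2\le C\ep^{1/2}+C\ell^{-3/2}\int_0^t|e^{2\m r}-1|\,r^{-3/2}\,dr .
\end{equation}

(1) By \eqref{z}, $\ell^{1/2}z(x,t)\to0$ in $L^2$. Apply Theorem \ref{main} with $T=\ep^{-2}$, for which $M(T)\sim2\pi/(3\ell)$. It gives $\ell^{1/2}\bar u\to\sqrt{2\pi/3}\;\U$, and (1) follows.

(2) Let $A$ be large and fixed, and put $t_1=\tau-A$. We take $\ep$ so small that $t_1\ge\max\{1,\tau/2\}$. The constants below do not depend on $A$. Define
$$
a(x)=e^{t_1}\,\bar u(\sqrt\tau\,x,t_1).
$$
Apply Theorem \ref{main} with $T=\tau/\ep^2$. We still have $M(T)\sim2\pi/(3\ell)$, so that $e^{2\tau}M(T)/\tau\to8\pi$. Since $t_1/\tau\to1$, the field $a$ converges in law to $e^{-A}\Psi$.

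By \eqref{z} and the definition of $\tau$,
$$
e^{t_1}\|z(y,t_1)\|_2\le Ce^{3t_1}(t_1\ell)^{-3/2}\le Ce^{-3A}.
$$
Together with Proposition \ref{duhamel}(2), this gives
\begin{equation}\label{flat}
\|u^\ep(y,t_1)-a(x)\|_2\le Ce^{-3A}+C\tau^{-1/2}\,|y-\sqrt\tau\,x| .
\end{equation}
The solution of the equation in \eqref{AC} with $\m=1$ and constant datum $b$ is
$$
\Phi_r(b)=\frac b{\sqrt{e^{-2r}+(1-e^{-2r})\,b^2}} .
$$
For each realization of the noise we compare $u^\ep$ with this solution, taking $b=a(x)$ at time $t_1$. For $r>0$ we obtain
$$
|u^\ep(\sqrt\tau\,x,t_1+r)-\Phi_r(a(x))|\le e^r\int G_r(\sqrt\tau\,x-y)\,|u^\ep(y,t_1)-a(x)|\,dy .
$$
Take $r=A+t$, with $A>|t|$. By \eqref{flat},
$$
\limsup_{\ep\to0}\big\|u^\ep(\sqrt\tau\,x,\tau+t)-\Phi_{A+t}(a(x))\big\|_2\le Ce^{t-2A}.
$$
Finally, $\Phi_{A+t}(a(x))$ converges, jointly in law for finitely many $(x,t)$, to
$$
\Phi_{A+t}(e^{-A}\Psi(x))=\frac{\Psi(x)}{\sqrt{e^{-2t}+(1-e^{-2A-2t})\Psi(x)^2}} .
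$$
Letting $A\to\infty$ we get (2).
\end{proof}

\end{document}
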